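\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pb}{{\bar p}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator{\err}{err}

\title{Concentration of Polynomials of Mean-Field Spin Glasses\\ up to the Static Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Gibbs measure of a mixed $p$-spin model, Ising or spherical, satisfies dimension-free concentration inequalities for all polynomials at every temperature above the static transition. The bounds have the same form as for independent Gaussians, and they hold simultaneously for all small external fields. We obtain them by showing that the Gibbs measure satisfies a dimension-free logarithmic Sobolev inequality once Gaussian noise of constant variance is added to each spin. The range of temperatures includes the shattered phase, where the Glauber dynamics is exponentially slow and Lipschitz functions need not concentrate at all. For Ising spins we show that the threshold is sharp.
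\end{abstract}

\section{Introduction}

The \emph{mixed $p$-spin model} is the standard model of spins with dense, frustrated interactions. Fix a nonzero polynomial $\xi(s)=\sum_{p=2}^{\pb}\gamma_p^2s^p$, and let $G_p\in(\R^n)^{\otimes p}$ be independent tensors with independent standard Gaussian entries. Let $\pi$ be the uniform distribution on $\{\pm1\}^n$ (Ising spins) or on the sphere of radius $\sqrt n$ (spherical spins). The Hamiltonian, and the Gibbs measure at inverse temperature $\beta$ with external field $h\in\R^n$, are
\[
H(x)=\sum_{p=2}^{\pb}\frac{\gamma_p}{n^{(p-1)/2}}\langle G_p,x^{\otimes p}\rangle,
\qquad
\mu_h(dx)\propto e^{\beta H(x)+h\cdot x}\,\pi(dx).
\]
Ising spins with $\xi(s)=s^2/2$ give the Sherrington--Kirkpatrick (SK) model. The high-temperature phase ends at the \emph{static transition}
\[
\beta_c=\sup\Big\{\beta\ge0:\ \tfrac1n\E\log\textstyle\int e^{\beta H}d\pi\to\beta^2\xi(1)/2\Big\}.
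\]

Daskalakis, Dikkala and Kamath \cite{DDK17} showed that polynomials of an Ising model concentrate almost as well as polynomials of independent spins, and used this to test hypotheses about network data. They assumed high temperature in the sense of Dobrushin's condition. We ask whether such concentration holds in the whole thermodynamic high-temperature phase.

There is a real obstacle. The proof in \cite{DDK17} and its later refinements go through rapid mixing of the Glauber dynamics, or through a functional inequality which implies it. A $p$-spin model can lose these properties long before $\beta_c$. For Ising spins with $\xi(s)=s^p$ and $p$ large, $\beta_c$ is close to $\sqrt{2\log2}$. Yet from about $\sqrt{2\log p/p}$ onwards the Gibbs measure is \emph{shattered}: it is spread over exponentially many clusters, which lie at linear distance from each other \cite{GJK23,ElA24}. In that phase there are Lipschitz functions with variance of order $n^2$.

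We show that polynomials do not detect shattering. To state the result, let $B$ be a tensor of order $k$ and let $\mathcal J=\{J_1,\dots,J_\ell\}$ be a partition of $[k]$. Write $\|B\|_{\mathcal J}$ for the norm of $B$ as an $\ell$-linear form on the Euclidean spaces $(\R^n)^{\otimes J_1},\dots,(\R^n)^{\otimes J_\ell}$. The two extreme cases are the Frobenius norm $|B|$ and the operator norm $\|B\|$.

\begin{theorem}\label{thm:main}
Let $\beta<\beta_c$. There are positive constants $c,C,\rho,\sigma$ and $(c_d)_{d\ge1}$, depending only on $\xi$ and $\beta$, such that for large $n$ the following holds with probability at least $1-e^{-cn}$. For every $h$ with $|h|\le\rho\sqrt n$, and $X\sim\mu_h$:
\begin{enumerate}
\item[(a)] $\|\Cov X\|\le C$ and $|\E X|\le C(1+|h|)$.
\item[(b)] If $g$ is an independent standard Gaussian vector and $W=X+\sigma g$, then every bounded Lipschitz $f$ satisfies
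\[
\Ent f^2(W)\le C\,\E|\nabla f(W)|^2 .
\]
\item[(c)] For every $d\ge1$, every polynomial $f$ of degree $d$ and every $r>0$,
\[
\Pr\big[|f(X)-\E f(X)|\ge r\big]\le2\exp\bigg(-c_d\min_{1\le k\le d}\ \min_{\mathcal J}\Big(\frac{r}{\|\E\nabla^kf(X)\|_{\mathcal J}}\Big)^{2/\#\mathcal J}\bigg),
\]
where $\mathcal J$ runs over the partitions of $[k]$.
\end{enumerate}
In (a)--(c) the tensors $G_p$ are held fixed.
\end{theorem}

We make several comments on the statement.
\begin{itemize}
\item For $d=2$ and $h=0$ we get the Hanson--Wright inequality, for all symmetric matrices $B$ at once:
\[
\Pr\big[|X^\top BX-\E X^\top BX|\ge r\big]\le2\exp\big(-c\min\{r^2/|B|^2,\ r/\|B\|\}\big).
\]
\item Suppose the top-degree coefficients of $f$ lie in $[-1,1]$, and the lower-order terms are chosen so that $\E\nabla^kf(X)=0$ for $1\le k<d$. For $d=2$ this is the centering used in \cite{DDK17} under an external field. Then (c) gives the tail $2\exp(-c_d'r^{2/d}/n)$, and so the radius $n^{d/2}$ with no logarithmic loss.
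\item Both the polynomial and the field may depend on the disorder. The field may be of constant size at every site.
\item For Gaussian vectors the bound in (c) can be reversed up to constants \cite{Lat06,AW15}. In Section~\ref{sec:tight} we show that, for Ising spins, the theorem fails at every $\beta>\beta_c$. We also show that (c) has no analogue for Lipschitz functions. We do not treat $\beta=\beta_c$ or large fields.
\end{itemize}

\subsection{Related Work}
Under Dobrushin-type conditions, concentration of polynomials was proved in \cite{DDK17} and, independently, by Gheissari, Lubetzky and Peres \cite{GLP18}. It was sharpened in \cite{GSS19,AKPS19}. The last of these papers obtains bounds of the form (c), a form which goes back to Lata{\l}a \cite{Lat06} and Adamczak and Wolff \cite{AW15}.

Spin glasses violate Dobrushin's condition at every fixed $\beta>0$. Functional inequalities for them at small $\beta$ were obtained in \cite{BB19,EKZ22,ABXY22,AJKPV24}. For the SK model, Wang \cite{Wan26} proved a modified logarithmic Sobolev inequality for $\beta<1/2$, and a recent preprint \cite{OAI26} proves a Poincar\'e inequality at zero field for all $\beta<1$. These are inequalities for the spin dynamics, so their analogues are false in a shattered phase.

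Parts of (a) are known in special cases. For the zero-field SK model, the covariance bound was conjectured by Talagrand and proved by El Alaoui and Gaitonde \cite{EG22} and by Brennecke, Schertzer, Xu and Yau \cite{BSXY22}. Du, Huang, Mohanty and Rajaraman \cite{DHMR26} treat the fields produced by stochastic localization. For spherical spins in a given small field, Huang, Mohanty, Rajaraman and Wu \cite{HMRW24} bound the covariance under a replica symmetry condition, by comparing the model with its quadratic part; see also \cite{HMP26}. We know of no earlier covariance bound up to $\beta_c$ for general Ising mixtures, or uniformly in the field. Nor do we know of a version of (b) or (c) that covers a shattered phase.

Our proof uses the free energy of Thouless, Anderson and Palmer (TAP) \cite{TAP77}. The recentering of the Hamiltonian, and the uniform upper bound in Section~\ref{sec:macro}, follow ideas of Subag \cite{Sub18}, Chen, Panchenko and Subag \cite{CPS23}, and Belius and Kistler \cite{BK19}. We also use planting as in \cite{EMS23}, and the Maurey--Pisier rotation argument \cite{Pis86}. The main new step is the iteration in Section~\ref{sec:linear}, which reduces the error in the TAP equations from order $\sqrt n$ to order one.

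\subsection{Organization}
Section~\ref{sec:prelim} collects notation and basic facts. Section~\ref{sec:macro} proves concentration at the macroscopic scale. Section~\ref{sec:linear} upgrades it to part (a) of Theorem~\ref{thm:main}. Section~\ref{sec:poly} deduces parts (b) and (c) and discusses tightness.

\section{Preliminaries}\label{sec:prelim}

Fix $\beta<\beta_c$, put $t_*=\beta^2$, and fix $t^+\in(t_*,\beta_c^2)$. We may assume $\pb\ge3$. The dimension $n$ is always large. Unless we indicate otherwise, $c$ and $C$ are positive constants depending only on $\xi$ and $\beta$, whose values may change from line to line. We write
\[
B_\rho=\{u\in\R^n:|u|\le\rho\sqrt n\},\qquad R(x,x')=x\cdot x'/n,\qquad \|V\|_k=(\E|V|^k)^{1/k},
\]
and $\mathcal W_k$ for the $k$-Wasserstein distance in the Euclidean norm.

Let $F_0(u)=\log\int e^{u\cdot x}d\pi$, $\ \pi_u=e^{u\cdot x-F_0(u)}\pi$ and $m(u)=\nabla F_0(u)$. Then
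\begin{equation}\label{eq:base}
m(0)=0,\qquad 0\preceq\nabla^2F_0\preceq I .
\end{equation}
On the cube this holds because $F_0(u)=\sum_i\log\cosh u_i$. On the sphere, the product formula for Bessel functions gives $F_0(u)=\sum_j\log(1+a_j|u|^2)$ with $a_j>0$, whence $\nabla^2F_0(u)\preceq\nabla^2F_0(0)=I$.

A density $e^{-V}$ on a convex set is \emph{$\alpha$-strongly log-concave} if $V-\alpha|\cdot|^2/2$ is convex. Such a law satisfies $\Var f\le\alpha^{-1}\E|\nabla f|^2$ and $\Ent f^2\le2\alpha^{-1}\E|\nabla f|^2$. In particular its centered linear functions are sub-Gaussian \cite{BGL14}. We will use the following standard comparison.

\begin{lemma}\label{lem:langevin}
Let $\nu\propto e^{-V}$ and $\tilde\nu\propto e^{-\tilde V}$ be laws on $\R^n$ with all moments finite, and with $\nabla V,\nabla\tilde V$ Lipschitz. If $\tilde\nu$ is $\alpha$-strongly log-concave, then $\mathcal W_k(\nu,\tilde\nu)\le\alpha^{-1}\|\nabla V-\nabla\tilde V\|_{L^k(\nu)}$ for all $k\ge1$.
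\end{lemma}
\begin{proof}
Drive the two stationary Langevin diffusions $Y,\tilde Y$ by the same Brownian motion. Then $\frac{d}{ds}|Y_s-\tilde Y_s|\le-\alpha|Y_s-\tilde Y_s|+|\nabla V-\nabla\tilde V|(Y_s)$ for almost every $s$. Integrate, take $L^k$ norms, and let $s\to\infty$.
\end{proof}

\subsection{The Hamiltonian}
We have $\E H(x)H(x')=n\xi(R(x,x'))$. Put $N(H)=\max_pn^{-1/2}\|G_p\|$. A net argument gives a constant $N_0$ with
\begin{equation}\label{eq:N}
\E\big[(1+N(H))\mathbf 1\{N(H)>N_0\}\big]\le e^{-n}.
\end{equation}
For $m,m'\in B_1$ and a deterministic tensor $M$, the definition of $H$ gives
\begin{gather}
\|\nabla^kH(m)\|\le CN(H)\,n^{1-k/2},\label{eq:op}\\
\Var\langle\nabla^kH(m),M\rangle\le Cn^{1-k}|M|^2,\qquad
\Var\langle\nabla^2H(m)-\nabla^2H(m'),M\rangle\le Cn^{-2}|m-m'|^2|M|^2.\label{eq:var}
\end{gather}

Replacing the entries of the $G_p$ by independent Brownian motions gives a process $H_t$, where $H_t$ has the law of $\sqrt t\,H$. Set
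\[
F_t(h)=\log\int e^{H_t(x)+h\cdot x}d\pi,\qquad
\mu_{t,h}=e^{H_t(x)+h\cdot x-F_t(h)}\pi,\qquad
\mu_t=\mu_{t,0},\qquad
Z_t=e^{F_t(0)-tn\xi(1)/2}.
\]
The measure in Theorem~\ref{thm:main} is $\mu_{t_*,h}$. Its mean is $\nabla F_{t_*}(h)$ and its covariance is $\nabla^2F_{t_*}(h)$.

Write $\PP$ for the law of the disorder. Under the \emph{planted law} $\QQ$, we draw $x^*\sim\pi$ and add $tn\xi(R(x,x^*))$ to $H_t(x)$ for all $t$. The $\QQ$-law of $H_t$ has density $Z_t$ with respect to its $\PP$-law, and the conditional law of $x^*$ given $H_t$ is $\mu_t$.

\begin{lemma}\label{lem:plant}
For each $\ve>0$ there is $c_\ve>0$ such that, for all $t\le t^+$, the event $|\log Z_t|>\ve n$ has probability at most $e^{-c_\ve n}$ under both $\PP$ and $\QQ$. Moreover $t_*\xi''(0)<1$.
\end{lemma}
\begin{proof}
Since $Z_t$ is a martingale of mean one, $\E\log Z_t$ is nonpositive and nonincreasing. As $t^+<\beta_c^2$, it is $o(n)$ uniformly in $t\le t^+$. Also, $\log Z_t$ is a $C\sqrt n$-Lipschitz function of standard Gaussians. This proves the claim for $\PP$.

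Under $\QQ$, the law of $\log Z_t$ given $x^*$ does not depend on $x^*$, by symmetry. So $\log Z_t$ has the same Gaussian concentration around its $\QQ$-mean. For every $\ve>0$ we have $\QQ(|\log Z_t|\le\ve n)\ge e^{-\ve n}/2$. This forces the $\QQ$-mean to be $o(n)$, uniformly in $t$, and proves the claim for $\QQ$.

Let $b^2=t^+\xi''(0)$ and suppose $b>1$. Under $\PP$, the matrix $b^{-1}\nabla^2H_{t^+}(0)$ is a GOE matrix with spectral edge $2$. Under $\QQ$ it has the extra term $b\,x^*x^{*\top}/n$, and its top eigenvalue tends to $b+1/b>2$ in probability \cite{FP07}. So some event $\mathcal E$ determined by $H_{t^+}$ has $\PP(\mathcal E)\le e^{-cn}$ and $\QQ(\mathcal E)\to1$. For small $\ve$ this contradicts $\QQ(\mathcal E)\le e^{\ve n}\PP(\mathcal E)+e^{-c_\ve n}$. Hence $b\le1$, and $t_*\xi''(0)<1$.
\end{proof}

\subsection{The TAP Energy}
For $m\in B_1$, write $q=|m|^2/n$ and $y=x-m$. Define
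\begin{align*}
U_t(m)&=H_t(m)+\tfrac{tn}2\,\omega(q),\qquad\text{where }\omega(q)=\xi(1)-\xi(q)-(1-q)\xi'(q),\\
H^m(x)&=H(x)-H(m)-\nabla H(m)\cdot y,\\
\Psi_t^m(x)&=H_t(x)-U_t(m)-\nabla U_t(m)\cdot y
=H_t^m(x)-t\big[\tfrac n2\omega(q)-(1-q)\xi''(q)\,m\cdot y\big].
\end{align*}
Let $\nu$ be a probability measure on the support of $\pi$, and put $M_k=\int y^{\otimes k}d\nu$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
\int H^m\,d\nu=\sum_{k=2}^{\pb}\frac1{k!}\langle\nabla^kH(m),M_k\rangle .
\end{equation}

\begin{lemma}\label{lem:recenter}
If $|x|^2=n$, then $\E e^{\Psi_t^m(x)}=e^{t\chi_m(x)}$, where $|\chi_m(x)|\le C(m\cdot y)^2/n$. For deterministic $\nu$,
\[
\int|\chi_m|\,d\nu+\Var\int H^md\nu\le C\|M_2\|.
\]
\end{lemma}
\begin{proof}
Put $a=m\cdot y/n$. Then $x\cdot y=n(1-q-a)$ and $|y|^2=n(1-q-2a)$. Differentiating the covariance of $H$, we find
\[
\tfrac1n\Var H^m(x)=\xi(1)+\xi(q)-2\xi(q+a)-2(1-q-a)\xi'(q+a)+(1-q)\xi'(q)+\xi''(q)a^2 .
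\]
This equals $\omega(q)-2(1-q)\xi''(q)a+O(a^2)$, which gives both bounds on $\chi_m$. Next, $|y|^2\le4n$, so
\[
|M_k|^2=\iint(y\cdot y')^k\,d\nu\,d\nu\le(4n)^{k-2}|M_2|^2\le(4n)^{k-1}\|M_2\|.
\]
Now apply \eqref{eq:var} to \eqref{eq:taylor}.
\end{proof}

\begin{lemma}\label{lem:regular}
There are constants $C_0$ and $\theta,\rho_0\in(0,1)$ such that, for each $t\le t_*$, with probability at least $1-e^{-cn}$,
\begin{equation}\label{eq:regular}
\|\nabla^2U_t\|\le C_0\ \text{ on }B_1,\qquad \nabla^2U_t\preceq(1-\theta)I\ \text{ on }B_{\rho_0}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:N} and \eqref{eq:op}, with the stated probability
\[
\|\nabla^2U_t(m)-\nabla^2H_t(0)+t\xi''(0)I\|\le C|m|/\sqrt n\qquad(m\in B_1).
\]
Let $b_t^2=t\xi''(0)$. For any fixed $\ve>0$, the GOE bound $\|\nabla^2H_t(0)\|\le2b_t+\ve$ fails with exponentially small probability. Finally, $2b_t-b_t^2\le1-(1-b_{t_*})^2<1$ by Lemma~\ref{lem:plant}.
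\end{proof}

We call $H_t$ \emph{regular} if \eqref{eq:regular} holds.

\section{Concentration at the Macroscopic Scale}\label{sec:macro}

In this section we prove a sub-Gaussian bound for linear functions, in its dual form and with an additive error $\ve n$. It will be important that $c_1$ does not depend on $\ve$.

\begin{theorem}\label{thm:macro}
There is $c_1>0$ with the following property. For each $\ve>0$ there is $c_\ve>0$ such that, for each $t\le t_*$, with probability at least $1-e^{-c_\ve n}$, all probability measures $\nu\ll\pi$ satisfy
\[
\KL(\nu\|\mu_t)\ge c_1|\mean\nu|^2-\ve n .
\]
\end{theorem}

We first rule out large means, using the overlap of two samples. Small means are then handled by the TAP energy.

\subsection{Large Overlaps Are Exponentially Unlikely}
Bounds of the following kind are known for several mixtures; see for example \cite{Che19}. We give a proof that covers all of them.

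\begin{lemma}\label{lem:overlap}
For each $\delta>0$ there is $c_\delta>0$ such that $\E\mu_t^{\otimes2}(\xi(R)\ge\delta)\le e^{-c_\delta n}$ for all $t\le t_*$.
\end{lemma}
\begin{proof}
Suppose not. Then along a subsequence, with times $t=t_n\le t_*$, the expectation is $e^{-o(n)}$. By Lemma~\ref{lem:plant}, the same is true under $\QQ$. Along this subsequence put
\[
\phi_n(s)=\E_\QQ\,\mu_t^{\otimes2}(\xi(R)\ge s),\qquad
a=\sup\{s:\limsup n^{-1}\log\phi_n(s)=0\}\in[\delta,\xi(1)].
\]
Passing to a further subsequence, we have $\phi_n(0.9a)=e^{-o(n)}$ and $\phi_n(1.1a)\le e^{-3c'n}$ for some $c'>0$.

Let $S=\{x:\xi(R(x,x^*))\ge0.9a\}$, so that $\E_\QQ\mu_t(S)=\phi_n(0.9a)$. Fix a small $\tau\in(0,t^+-t_*)$. With $\QQ$-probability $e^{-o(n)}$,
\begin{equation}\label{eq:rare}
\mu_t(S)\ge e^{-o(n)},\qquad \log Z_t\ge-0.1a\tau n,\qquad \mu_t^{\otimes2}(\xi(R)\ge1.1a)\le e^{-2c'n},
\end{equation}
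because the last two conditions fail with exponentially small probability. Condition on a pair $(x^*,H_t)$ satisfying \eqref{eq:rare}, and let $\nu=\mu_t(\,\cdot\mid S)$.

The increment $H_{t+\tau}-H_t$ equals $\sqrt\tau H'+\tau n\xi(R(\cdot,x^*))$, where $H'$ is a fresh copy of $H$. Hence
\[
\log Z_{t+\tau}\ge\log Z_t+\log\mu_t(S)+0.9a\tau n+\log Z',\qquad Z'=\int e^{\sqrt\tau H'-\tau n\xi(1)/2}d\nu .
\]
Gaussian integration by parts gives $\E\log Z'=-\frac n2\int_0^\tau\E\,\nu_s^{\otimes2}[\xi(R)]\,ds$, where $\nu_s\propto e^{\sqrt sH'}\nu$. When $N(H')\le N_0$, we have $\nu_s^{\otimes2}\le e^{C\sqrt\tau n}\nu^{\otimes2}$. So if $C\sqrt\tau\le c'$, the integrand is at most $1.1a+o(1)$. By Gaussian concentration, $\log Z'\ge-0.6a\tau n$ with conditional probability at least $1/2$.

We conclude that $\QQ(\log Z_{t+\tau}\ge0.1a\tau n)\ge e^{-o(n)}$. This contradicts Lemma~\ref{lem:plant}.
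\end{proof}

\subsection{Proof of Theorem~\ref{thm:macro}}
All events below have probability at least $1-e^{-c_\ve n}$. Let $\zeta>0$ be small, depending on $\ve$.

\emph{Step 1: measures with small covariance and small mean.} For $m\in B_1$, let
\[
\Sigma(m)=\sup_\nu\Big\{\int\big(\Psi_t^m(x)+m\cdot x-\tfrac12|m|^2\big)d\nu-\KL(\nu\|\pi)\Big\},
\]
where $\nu$ ranges over the measures with $\|\int(x-m)^{\otimes2}d\nu\|\le2\zeta n$. By the Gibbs variational principle and Lemma~\ref{lem:recenter},
\[
\Sigma(m)\le C\zeta n+\log\int e^{\Psi_t^m-t\chi_m+m\cdot x-|m|^2/2}\,d\pi .
\]
The integral has expectation $e^{F_0(m)-|m|^2/2}\le1$, so $\E\Sigma(m)\le C\zeta n$. By Lemma~\ref{lem:recenter} again, $\Sigma(m)$ is a supremum of Gaussian variables of variance at most $C\zeta n$. For small $\zeta$ it therefore exceeds $\ve n/2$ with probability at most $e^{-c\ve^2n/\zeta}$. This allows a union bound over a $\sqrt{\zeta n}$-net of $B_1$, which has at most $(3/\sqrt\zeta)^n$ points.

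Suppose that $\Sigma\le\ve n/2$ on the net, that $H_t$ is regular, and that $\log Z_t\ge-\ve n$. Let $\nu$ have mean $m$ and $\|\Cov\nu\|\le\zeta n$. Then $\nu$ is admissible at the net point nearest to $m$. Since $\|\nabla^2U_t\|\le C_0$,
\[
\int H_t\,d\nu-\KL(\nu\|\pi)\le U_t(m)-\tfrac12|m|^2+\ve n .
\]
We have $F_t(0)=U_t(0)+\log Z_t$ and $\nabla U_t(0)=0$. So if $m\in B_{\rho_0}$, then \eqref{eq:regular} gives
\[
\KL(\nu\|\mu_t)\ge U_t(0)-U_t(m)+\tfrac12|m|^2-2\ve n\ge\tfrac\theta2|m|^2-2\ve n .
\]

\emph{Step 2: measures with large mean.} If $m=\mean\nu\notin B_{\rho_0}$, then $\nu^{\otimes2}(R\ge\rho_0^2/2)\ge\rho_0^2/2$. By Lemma~\ref{lem:overlap} and Markov's inequality, we may assume $\mu_t^{\otimes2}(R\ge\rho_0^2/2)\le e^{-cn}$, with $c$ independent of $\ve$. Data processing then gives $2\KL(\nu\|\mu_t)\ge c\rho_0^2n/2-\log2$. Combining the two steps, there is $c_1\in(0,1)$, independent of $\ve$, such that
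\begin{equation}\label{eq:smallcov}
\KL(\nu\|\mu_t)\ge c_1|\mean\nu|^2-2\ve n\qquad\text{whenever }\|\Cov\nu\|\le\zeta n .
\end{equation}

\emph{Step 3: general measures.} Split $\nu$ into cells, in rounds. In each round, cut every cell by the hyperplane through its mean orthogonal to a top eigenvector $v$ of its covariance. If the top eigenvalue is $\ell$, then $\E|v\cdot(x-\E x)|\ge\ell/(2\sqrt n)$ within the cell. So the cut lowers the average trace of the covariance in that cell by at least $\ell^2/(4n)$.

The initial trace is at most $n$. Hence, within $k=\lceil4/(\ve\zeta^2)\rceil$ rounds, we reach a partition in which the cells with $\ell>\zeta n$ have total weight at most $\ve$. Write $\nu=\sum_iw_i\nu_i$ for this partition. By \eqref{eq:smallcov} and Jensen's inequality,
\[
\KL(\nu\|\mu_t)\ge\sum_iw_i\KL(\nu_i\|\mu_t)-k\log2\ge c_1|\mean\nu|^2-4\ve n .
\]
Replacing $\ve$ by $\ve/4$ completes the proof. \qed

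\section{Concentration of Measure for Linear Functions}\label{sec:linear}

This section contains the main argument. It proves part (a) of Theorem~\ref{thm:main}, which follows from the next statement by integrating the Hessian.

\begin{theorem}\label{thm:cov}
There is $\rho_1>0$ such that, with probability at least $1-e^{-cn}$,
\[
|\nabla F_{t_*}(0)|\le C\qquad\text{and}\qquad\sup_{h\in B_{\rho_1}}\|\nabla^2F_{t_*}(h)\|\le C .
\]
\end{theorem}

\subsection{Overview of the Technique}
The TAP equations predict the mean of $\mu_{t,h}$. Suppose that the prediction is correct to within a distance $A$, outside a very small set of fields. Theorem~\ref{thm:macro} gives this with $A$ of order $\sqrt n$. We will show that $A$ can then be replaced by $A/2$, unless $A$ is already bounded.

First, the hypothesis implies that after adding Gaussian noise, a sample from $\mu_{t,h}$ is within distance $O(A)$ of a strongly log-concave vector. This describes its moment tensors. Second, the moment tensors determine how the free energy responds to fresh disorder. Over a time interval of length $\tau$, the local increments of the difference between the true and TAP free energies change by only $O(\sqrt\tau A^2)$. Third, the free energy is convex in $h$, so an error of $A/2$ in its gradient forces a local increment of order $A^2$.

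If the TAP equations are already accurate at the start of the interval and $\tau$ is a small constant, the last two statements rule out an error of $A/2$. We halve $O(\log n)$ times within each interval, and we reach $t_*$ after a bounded number of intervals. No Markov chain on the spins is used, which is why shattering does not interfere.

\subsection{Setup}
It is convenient to parametrize fields by $u\in\R^n$. With $m=m(u)$, define
\[
h_t(u)=u-\nabla U_t(m),\qquad
\err_t(u)=\nabla F_t(h_t(u))-m,\qquad
D_t(u)=\log\int e^{\Psi_t^m}d\pi_u .
\]
Thus $h_t(u)$ is the field for which $m(u)$ solves the TAP equations, and $h_t(0)=0$. The probability measure proportional to $e^{\Psi_t^m}\pi_u$ is $\mu_{t,h_t(u)}$.

Suppose that $H_t$ is regular. The Legendre transform $F_0^*$ is $1$-strongly convex by \eqref{eq:base}, so $F_0^*-U_t$ is $\theta$-strongly convex on $B_{\rho_0}$. Therefore the \emph{TAP free energy}
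\[
\Phi_t(h)=\max_{m\in B_{\rho_0}}\{h\cdot m+U_t(m)-F_0^*(m)\}
\]
is convex on $\R^n$. Its gradient is the maximizer, and it is $\theta^{-1}$-Lipschitz. If $u\in B_{\rho_0}$, then $m(u)\in B_{\rho_0}$ and $u\in\partial F_0^*(m(u))$, so $m(u)$ is the maximizer at $h_t(u)$. This gives, for $u\in B_{\rho_0}$,
\begin{equation}\label{eq:D}
D_t(u)=(F_t-\Phi_t)(h_t(u)),\qquad \err_t(u)=(\nabla F_t-\nabla\Phi_t)(h_t(u)).
\end{equation}
It also gives $u=h+\nabla U_t(\nabla\Phi_t(h))$ for $h=h_t(u)$. So $h_t$ is $L$-bi-Lipschitz on $B_{\rho_0}$, with $L=1+(1+C_0)/\theta$. By invariance of domain,
\begin{equation}\label{eq:open}
h_t\big(\{u':|u'-u|\le r\}\big)\supset\{h:|h-h_t(u)|\le r/L\}
\end{equation}
whenever the ball on the left lies in $B_{\rho_0}$.

\begin{corollary}\label{cor:start}
There is a constant $K\ge1$ with the following property. For each $\rho\in(0,\rho_0]$ there is $c_\rho>0$ such that, for each $t\le t_*$, with probability at least $1-e^{-c_\rho n}$, the Hamiltonian $H_t$ is regular and $\sup_{B_\rho}|\err_t|\le K\rho\sqrt n$.
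\end{corollary}
\begin{proof}
Use Theorem~\ref{thm:macro} with $\ve=\rho^2$. Taking $\nu=\mu_t$ gives $|\nabla F_t(0)|\le C\rho\sqrt n$. Taking $\nu=\mu_{t,h}$ and using the convexity of $F_t$ gives
\[
c_1|\nabla F_t(h)|^2-\rho^2n\le\KL(\mu_{t,h}\|\mu_t)\le h\cdot(\nabla F_t(h)-\nabla F_t(0)).
\]
Hence $|\nabla F_t(h)|\le C\rho\sqrt n$ on $B_{L\rho}$, which contains $h_t(B_\rho)$. Finally, $|m(u)|\le|u|$.
\end{proof}

Let $\lambda$ be Lebesgue measure on $\R^n$ plus a unit mass at the origin. The extra mass serves only to control the mean at zero field.

\begin{definition}
The Hamiltonian $H_t$ is \emph{$(\rho,A,\kappa)$-accurate} if it is regular and
\[
\lambda\{u\in B_\rho:|\err_t(u)|>A\}\le A^{-\kappa n}.
\]
\end{definition}

\subsection{Accuracy Implies Approximate Log-Concavity}
In this subsection and the next, $t\le t_*$ and $H_t$ is a fixed regular Hamiltonian. We assume that
\begin{equation}\label{eq:hyp}
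\rho\le\rho_0,\qquad A\ge1,\qquad\sigma^2\ge2/\theta,\qquad
\lambda\{u\in B_\rho:|\err_t(u)|>A\}\le(eL\sigma)^{-n}.
\end{equation}
The constants $C$ do not depend on $\rho$, $A$ or $\sigma$. Let $X_u\sim\mu_{t,h_t(u)}$, and let $g$ be an independent standard Gaussian vector. Although \eqref{eq:hyp} allows exceptional points, the next lemma has none.

\begin{lemma}\label{lem:structure}
For each $u\in B_{\rho-3L/\sigma}$ there is a $(2\sigma^2)^{-1}$-strongly log-concave vector $T_u$ such that, for all $u,u'$ in this ball,
\begin{gather}
\mathcal W_{2\pb}(X_u+\sigma g,\,T_u)\le CA,\label{eq:W}\\
|\E T_u-\E T_{u'}|\le C|u-u'|,\qquad|\Cov T_u-\Cov T_{u'}|\le C\sigma^3|u-u'|.\label{eq:Tlip}
\end{gather}
Consequently,
\begin{equation}\label{eq:conseq}
\|\Cov X_u\|\le C(\sigma^2+A^2),\qquad|\E X_u-\E X_{u'}|\le C(A+|u-u'|).
\end{equation}
\end{lemma}
\begin{proof}
Let $h=h_t(u)$ and $Y=h+\sigma^{-2}(X_u+\sigma g)$. Because $|X_u|^2=n$, the density of $Y$ is proportional to $\exp(F_t(z)-\sigma^2|z-h|^2/2)$. Let $\tilde Y_u$ have density proportional to $\exp(\Phi_t(z)-\sigma^2|z-h|^2/2)$, which is $\sigma^2/2$-strongly log-concave. Put $T_u=\sigma^2(\tilde Y_u-h)$.

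With probability at least $1-e^{-n/2}$ we have $|g|\le2\sqrt n$. In that case $|Y-h|\le3\sqrt n/\sigma$, and $Y\in h_t(B_\rho)$ by \eqref{eq:open}. The image under $h_t$ of the exceptional set in \eqref{eq:hyp} has volume at most $(e\sigma)^{-n}$, and the density of $Y$ is at most $\sigma^n$. So by \eqref{eq:D}, we have $|\nabla F_t-\nabla\Phi_t|(Y)\le A$ with probability at least $1-2e^{-n/2}$. This quantity never exceeds $2\sqrt n$, so its $L^{2\pb}$ norm is at most $CA$. Lemma~\ref{lem:langevin} now gives \eqref{eq:W}.

The same lemma gives $\mathcal W_2(\tilde Y_u,\tilde Y_{u'})\le2L|u-u'|$. Integration by parts shows that $\E T_u=\E\nabla\Phi_t(\tilde Y_u)$, and the first bound in \eqref{eq:Tlip} follows. For the second, note that a centered random vector $S$ and a random tensor $M$ always satisfy
\begin{equation}\label{eq:bessel}
|\E[S\otimes M]|^2\le\|\Cov S\|\,\E|M|^2 ,
\end{equation}
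by Cauchy--Schwarz applied to each entry of $M$. Couple the centered versions $S,S'$ of $T_u,T_{u'}$ so that $\|S-S'\|_2\le2L\sigma^2|u-u'|$. Both have covariance at most $2\sigma^2I$. Apply \eqref{eq:bessel} to the two terms of $S\otimes(S-S')+(S-S')\otimes S'$.

Finally, \eqref{eq:conseq} follows from \eqref{eq:W}, \eqref{eq:Tlip} and $\|\Cov T_u\|\le2\sigma^2$.
\end{proof}

\subsection{Bounding the Response to Fresh Disorder}
Let $\dot H$ be an independent copy of $H$. Define
\[
M_k(u)=\E(X_u-m(u))^{\otimes k},\qquad\Lambda(u)=\int\dot H^{m(u)}\,d\mu_{t,h_t(u)} .
\]
Then $\Lambda(u)$ is the derivative of $D_t(u)$ when $H_t$ is moved in the direction $\dot H$, with $t$ held fixed.

\begin{lemma}\label{lem:response}
Assume \eqref{eq:hyp} and $\sigma^{2\pb}\le A\le\sqrt n$. Let $u,u'\in B_{\rho-3L/\sigma}$ satisfy $|u-u'|\le A$ and $|\err_t(u)|\le A$. Then $\|M_2(u')\|\le CA^2$, and
\[
\PP_{\dot H}\big[\Lambda(u')-\Lambda(u)>C(1+N(\dot H))A^2\big]\le e^{-cAn}.
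\]
\end{lemma}
\begin{proof}
Let $w\in\{u,u'\}$. By \eqref{eq:conseq}, $|\err_t(w)|\le CA$. Using the coupling in \eqref{eq:W}, we can write
\[
X_w-m(w)+\sigma g=S+V,\qquad S=T_w-\E T_w,\qquad\|V\|_{2\pb}\le CA .
\]
This already gives $\|M_2(w)\|\le C(\sigma^2+A^2)\le CA^2$. We claim that, for $2\le k\le\pb$,
\begin{equation}\label{eq:moments}
M_k(w)=\E V^{\otimes k}+\mathbf 1_{k=2}\,Q(w)+\mathcal R_k(w),\qquad|\mathcal R_k(w)|\le C\sigma^kA\,n^{(k-2)/2},
\end{equation}
where $Q(w)=\Cov T_w-\sigma^2I$.

Let $g'$ be a further independent standard Gaussian vector, and put $\tilde S=S+i\sigma g'$. All positive tensor powers of $g+ig'$ have mean zero, so $M_k(w)=\E(\tilde S+V)^{\otimes k}$. Expand this power. Apart from $\E V^{\otimes k}$, each term is a permutation of $E_{a,b}=\E[\tilde S^{\otimes a}\otimes V^{\otimes b}]$ with $a\ge1$ and $a+b=k$.

Take two independent copies $(\tilde S_1,V_1)$ and $(\tilde S_2,V_2)$. Sub-Gaussianity gives $\|\tilde S_1\cdot\overline{\tilde S_2}\|_{2a}\le C\sigma^2\sqrt n$. Therefore
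\[
|E_{a,b}|^2=\E\big[(\tilde S_1\cdot\overline{\tilde S_2})^a(V_1\cdot V_2)^b\big]\le C\sigma^{2a}n^{a/2}A^{2b}.
\]
Since $1\le A\le\sqrt n$, this is within the bound on $\mathcal R_k$ when $a\ge2$ and $b\ge1$, and also when $a\ge4$. Three cases remain.
\begin{itemize}
\item If $a=1$, then \eqref{eq:bessel} gives $|E_{1,b}|\le C\sigma A^b\le C\sigma An^{(k-2)/2}$.
\item If $(a,b)=(3,0)$, then $E_{3,0}=\E S^{\otimes3}$. For symmetric $B$, the Poincar\'e inequality gives $\Var(S^\top BS)\le C\sigma^4|B|^2$. So $|\E[S_j\,S\otimes S]|\le C\sigma^3$ for each coordinate $j$, and $|E_{3,0}|\le C\sigma^3\sqrt n$.
\item If $(a,b)=(2,0)$, then $E_{2,0}=Q(w)$.
\end{itemize}
This proves \eqref{eq:moments}.

Now insert \eqref{eq:moments} into \eqref{eq:taylor}. By \eqref{eq:op}, the terms $\E V^{\otimes k}$ contribute at most
\[
CN(\dot H)\sum_kn^{1-k/2}A^k\le CN(\dot H)A^2
\]
to $\Lambda(u')-\Lambda(u)$. The other terms add up to a centered Gaussian variable. We have $|Q(w)|\le\sigma^2\sqrt n$, $\ |Q(u')-Q(u)|\le C\sigma^3A$ and $|m(u')-m(u)|\le A$. So by \eqref{eq:var}, this variable has variance at most $C\sigma^{2\pb}A^2/n\le CA^3/n$. It exceeds $A^2$ with probability at most $e^{-cAn}$.
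\end{proof}

\subsection{Halving the Error}

\begin{lemma}\label{lem:halve}
There are constants $\eta\in(0,1/(16K)]$ and $\tau\in(0,1]$, depending only on $\xi$ and $\beta$, such that for each $\kappa\in(0,1/2]$ there is $A_1(\kappa)$ with the following property.

Let $\mathcal I\subset[0,t_*]$ be an interval of length at most $\tau$ with left endpoint $t$. Let $\rho\le\rho_0$ and $A_1(\kappa)\le A\le\sqrt n$, and assume that
\[
\rho'=\rho-\eta A/\sqrt n-3LA^{-\kappa/(2\pb)}>0 .
\]
Suppose that $H_t$ is $(\rho,\eta A,2\kappa)$-accurate with probability at least $1-\delta$. Suppose also that, for each $s\in\mathcal I$, the Hamiltonian $H_s$ is $(\rho,A,\kappa)$-accurate with probability at least $1-\delta$. Then, for each $t'\in\mathcal I$, the Hamiltonian $H_{t'}$ is $(\rho',A/2,\kappa)$-accurate with probability at least $1-Cn(\delta+2^{-\kappa n})$.
\end{lemma}
\begin{proof}
Put $r=\eta A$ and $\sigma=A^{\kappa/(2\pb)}$. For large $A_1(\kappa)$, a $(\rho,A,\kappa)$-accurate Hamiltonian satisfies \eqref{eq:hyp}. We may also assume $r^{2}\ge A$, so that a $(\rho,r,2\kappa)$-accurate Hamiltonian satisfies \eqref{eq:hyp} with $r$ in place of $A$.

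Let $\mathcal V$ be an $r/(2L^2)$-net of $\{v:|v|\le r\}$, with at most $C^n$ points. If $u\in B_{\rho'}$ and $v\in\mathcal V$, then $u$ and $u+v$ lie in $B_{\rho-3L/\sigma}$. For a function $f$, write $\Delta_vf(u)=f(u+v)-f(u)$.

\medskip
\emph{Step 1: a large error forces a large increment.} Suppose that $H_{t'}$ is regular, $u\in B_{\rho'}$ and $|\err_{t'}(u)|>A/2$. By \eqref{eq:open}, there is $v\in\mathcal V$ for which $\Delta_vh_{t'}(u)$ is within $r/(2L)$ of the vector of length $r/L$ in the direction of $\err_{t'}(u)$. We now use \eqref{eq:D}, the convexity of $F_{t'}$ and the smoothness of $\Phi_{t'}$. If $\eta\le1/(4L^4)$, they give
\begin{equation}\label{eq:lower}
\Delta_vD_{t'}(u)\ge\err_{t'}(u)\cdot\Delta_vh_{t'}(u)-\frac{(Lr)^2}{2\theta}\ge\frac{Ar}{4L}-\frac{L^3r^2}2\ge\frac{\eta A^2}{8L}.
\end{equation}

\emph{Step 2: increments at time $t$ are small.} Suppose that $H_t$ is $(\rho,r,2\kappa)$-accurate and $|\err_t(u)|\le r$. By the convexity of $F_t$ and $\Phi_t$, and then by \eqref{eq:conseq}, every $v\in\mathcal V$ satisfies
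\begin{equation}\label{eq:before}
\Delta_vD_t(u)\le\big(\nabla F_t(h_t(u+v))-m(u)\big)\cdot\Delta_vh_t(u)\le Cr^2\le\frac{\eta A^2}{16L},
\end{equation}
provided that $\eta$ is a small enough constant. We now fix $\eta$.

\medskip
\emph{Step 3: increments change little between $t$ and $t'$.} Fix $w\in\R^n$. By It\^o's formula, $s\mapsto D_s(w)$ is a martingale plus a term with drift
\[
J_s(w)=\int\chi_{m(w)}\,d\mu_{s,h_s(w)}-\frac12\Var_{\dot H}\int\dot H^{m(w)}d\mu_{s,h_s(w)} .
\]
By Lemma~\ref{lem:recenter}, $|J_s(w)|\le C\|M_2(w)\|$, where $M_2$ is computed for $H_s$.

Write $H_{t'}=H_t+\sqrt{t'-t}\,H'$, and let $H''$ be a further independent copy of $H$. For $\varphi\in[0,\pi/2]$, put
\[
H_{[\varphi]}=H_t+\sqrt{t'-t}\,(H'\sin\varphi+H''\cos\varphi),\qquad\dot H_{[\varphi]}=H'\cos\varphi-H''\sin\varphi .
\]
For each $\varphi$ these two are independent, with the laws of $H_{t'}$ and $H$. Let $\err_{[\varphi]}$ and $\Lambda_{[\varphi]}$ be the error and the response defined from this pair, with time parameter $t'$. Differentiating along $\varphi$ and averaging over $H''$ gives a formula for $D_{t'}(w)-\E[D_{t'}(w)\mid H_t]$. Adding the drift, we obtain
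\begin{equation}\label{eq:identity}
D_{t'}(w)-D_t(w)=\int_t^{t'}\E[J_s(w)\mid H_t]\,ds+\sqrt{t'-t}\int_0^{\pi/2}\E[\Lambda_{[\varphi]}(w)\mid H_t,H']\,d\varphi .
\end{equation}

In the rest of this step, ``accurate'' means $(\rho,A,\kappa)$-accurate. Let $\mathcal E_s$ be the event that $H_s$ is not accurate. Let $\mathcal E_s(u)$ be the event that $H_s$ is accurate but $|\err_s(u)|>A$. We always have $|J_s|\le Cn$. So by Lemma~\ref{lem:response}, for $u\in B_{\rho'}$,
\[
\max_{v\in\mathcal V}\Delta_vJ_s(u)\le CA^2+Cn\big(\mathbf 1_{\mathcal E_s}+\mathbf 1_{\mathcal E_s(u)}\big).
\]
Define $\mathcal E_{[\varphi]}$ and $\mathcal E_{[\varphi]}(u)$ in the same way from $H_{[\varphi]}$, and write $N=N(\dot H_{[\varphi]})$. Let $\mathcal E'_{[\varphi]}(u)$ be the event that neither of these two events occurs, but $\Delta_v\Lambda_{[\varphi]}(u)$ exceeds the threshold of Lemma~\ref{lem:response} for some $v\in\mathcal V$. Its probability is at most $C^ne^{-cAn}$. We always have $|\Lambda_{[\varphi]}|\le CNn$, so
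\[
\max_{v\in\mathcal V}\Delta_v\Lambda_{[\varphi]}(u)\le CA^2+Cn\big(N\mathbf 1_{N>N_0}+\mathbf 1_{\mathcal E_{[\varphi]}}+\mathbf 1_{\mathcal E_{[\varphi]}(u)}+\mathbf 1_{\mathcal E'_{[\varphi]}(u)}\big).
\]

Insert these two bounds into \eqref{eq:identity}. Collect the exceptional terms that do not depend on $u$ into a variable $\Theta\ge0$, and the others into $\Theta(u)\ge0$. For all $u\in B_{\rho'}$ and $v\in\mathcal V$, this gives
\begin{equation}\label{eq:change}
\Delta_vD_{t'}(u)-\Delta_vD_t(u)\le C_2\sqrt\tau A^2+\Theta+\Theta(u),
\end{equation}
where $C_2$ depends only on $\xi$ and $\beta$. By \eqref{eq:N}, the definition of accuracy, Fubini's theorem and $\lambda(B_1)\le C^n$,
\begin{equation}\label{eq:theta}
\E\Theta\le Cn(\delta+e^{-n}),\qquad
\E\int_{B_{\rho'}}\Theta(u)\,d\lambda\le Cn\big(A^{-\kappa n}+C^ne^{-cAn}\big)\le CnA^{-\kappa n}.
\end{equation}

\emph{Step 4: conclusion.} Choose $\tau$ so that $C_2\sqrt\tau\le\eta/(32L)$. Enlarge $A_1(\kappa)$ so that $\eta A^2/(32L)>2$ and $2^{\kappa n}\ge2$; the latter is possible because $n\ge A^2$. By \eqref{eq:theta} and Markov's inequality, the following all hold with probability at least $1-Cn(\delta+2^{-\kappa n})$: the Hamiltonian $H_{t'}$ is regular, $H_t$ is $(\rho,r,2\kappa)$-accurate, $\Theta\le1$, and
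\[
\lambda\{u\in B_{\rho'}:\Theta(u)>1\}\le\tfrac12(A/2)^{-\kappa n}.
\]
On this event, let $u\in B_{\rho'}$ have $|\err_{t'}(u)|>A/2$. Then either $\Theta(u)>1$ or $|\err_t(u)|>r$, since otherwise \eqref{eq:before} and \eqref{eq:change} contradict \eqref{eq:lower}. The points of the second kind have $\lambda$-measure at most $r^{-2\kappa n}\le A^{-\kappa n}\le\frac12(A/2)^{-\kappa n}$. Hence $H_{t'}$ is $(\rho',A/2,\kappa)$-accurate.
\end{proof}

\subsection{Iterating and Completing the Proof}
Call a time $t\le t_*$ \emph{good} if there are $\rho\in(0,\rho_0]$, $\kappa\in(0,1]$, $A_0\ge1$ and $c'>0$, all independent of $n$, such that for large $n$ and each $A\ge A_0$,
\[
\PP\big[H_t\text{ is }(\rho,A,\kappa)\text{-accurate}\big]\ge1-e^{-c'n}.
\]
Time $0$ is good, because $\err_0=0$. We show that if $t$ is good, then so is every time in $\mathcal I=[t,\min(t+\tau,t_*)]$. Since $\tau$ does not depend on the parameters that witness goodness, it will follow that $t_*$ is good.

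Let $t$ be good with parameters $\rho,2\kappa,A_0$. After decreasing $\rho$, we may assume $2K\rho\le1$. Choose a constant $A_2\ge\max(A_1(\kappa),A_0/\eta)$ so large that
\[
3L\sum_{i\ge1}(2^iA_2)^{-\kappa/(2\pb)}\le\rho/4 .
\]
Let $A\ge A_2$. We claim that each $H_s$ with $s\in\mathcal I$ is $(\rho/2,A,\kappa)$-accurate, except with exponentially small probability.

If $A\ge K\rho\sqrt n$, this is Corollary~\ref{cor:start}. Otherwise choose $j\le\log_2n$ with $K\rho\sqrt n\le2^jA<2K\rho\sqrt n$. By Corollary~\ref{cor:start}, each $H_s$ is $(\rho,2^jA,\kappa)$-accurate except with probability $e^{-c_\rho n}$. Apply Lemma~\ref{lem:halve} at the levels $2^jA,2^{j-1}A,\dots,2A$ in turn. Its hypothesis on $H_t$ holds at each level because $t$ is good. The total loss of radius is at most $4\eta K\rho+\rho/4\le\rho/2$. The final failure probability is at most $(Cn)^{\log_2n}e^{-c''n}$, for some $c''>0$ independent of $n$ and $A$. This proves the claim.

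Thus $t_*$ is good, say with parameters $\rho,\kappa,A_0$. Choose a constant $\sigma\ge\max(6L/\rho,\sqrt{2/\theta})$, and then a constant $A\ge A_0$ with $A^\kappa\ge eL\sigma$. With probability at least $1-e^{-cn}$, the Hamiltonian $H_{t_*}$ is regular and satisfies \eqref{eq:hyp}. By \eqref{eq:conseq}, the covariance is then bounded by a constant for all fields in $h_{t_*}(B_{\rho/2})$. By \eqref{eq:open}, this set contains $B_{\rho_1}$ with $\rho_1=\rho/(2L)$. Finally, the exceptional set has $\lambda$-measure less than one, so it omits the origin. Hence $|\nabla F_{t_*}(0)|=|\err_{t_*}(0)|\le A$. This proves Theorem~\ref{thm:cov}. \qed

\section{Concentration of Measure for Polynomials of Every Degree}\label{sec:poly}

We now prove parts (b) and (c) of Theorem~\ref{thm:main}, with $\rho=\rho_1/2$. The argument is deterministic. Fix a Hamiltonian satisfying the conclusion of Theorem~\ref{thm:cov}, write $F=F_{t_*}$, and let $C_3$ be the bound on $\|\nabla^2F\|$ in $B_{\rho_1}$. Take $\sigma=\max(1,8/\rho_1,\sqrt{2C_3})$ and $h\in B_{\rho_1/2}$. Let $\nu$ be the law of $W=X+\sigma g$, where $X\sim\mu_h$.

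\subsection{The Logarithmic Sobolev Inequality}
The density of $\nu$ is proportional to $\exp(F(h+w/\sigma^2)-|w|^2/(2\sigma^2))$. Hence $\nu$ conditioned on $B_{4\sigma}$ is $(2\sigma^2)^{-1}$-strongly log-concave. Also $\nu(B_{4\sigma})\ge1/2$. So a Lipschitz function $f_1$ supported in $B_{4\sigma}$ satisfies
\begin{equation}\label{eq:inner}
\Ent_\nu f_1^2\le4\sigma^2\int|\nabla f_1|^2d\nu+\log2\int f_1^2\,d\nu .
\end{equation}

Next let $f_2$ be a bounded Lipschitz function that vanishes on $B_{3\sigma}$. Write $\gamma_x$ for the law $N(x,\sigma^2I)$. Gaussian integration by parts and Cauchy--Schwarz give
\[
\int f_2^2|w-x|^2d\gamma_x\le2\sigma^2n\int f_2^2\,d\gamma_x+4\sigma^4\int|\nabla f_2|^2d\gamma_x .
\]
When $|x|^2=n$, we have $|w-x|\ge\max(2\sigma\sqrt n,\,2|w|/3)$ on the support of $f_2$. So the first term on the right is at most half of the left side. Averaging over $x\sim\mu_h$ gives
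\begin{equation}\label{eq:hardy}
\int f_2^2\,(1+\sqrt n\,|w|)\,d\nu\le C\int|\nabla f_2|^2d\nu .
\end{equation}
We now split the entropy over the mixture, as in \cite{CCN21}:
\[
\Ent_\nu f_2^2=\int\Ent_{\gamma_x}f_2^2\,d\mu_h(x)+\Ent_{\mu_h}\Big(x\mapsto\int f_2^2\,d\gamma_x\Big).
\]
The Gaussian logarithmic Sobolev inequality bounds the first term by $2\sigma^2\int|\nabla f_2|^2d\nu$. The conditional law of $X$ given $W=w$ is $\mu_{h+w/\sigma^2}$. So, by convexity of relative entropy, the second term is at most
\[
\int f_2^2(w)\,\KL(\mu_{h+w/\sigma^2}\|\mu_h)\,d\nu\le\frac{2\sqrt n}{\sigma^2}\int f_2^2\,|w|\,d\nu .
\]
Together with \eqref{eq:hardy}, this yields
\begin{equation}\label{eq:outer}
\Ent_\nu f_2^2+\int f_2^2\,d\nu\le C\int|\nabla f_2|^2d\nu .
\end{equation}

Finally, let $f$ be bounded and Lipschitz, and let $f_0$ be $f$ minus its $\nu$-average over $B_{4\sigma}$. The Poincar\'e inequality on this ball gives $\int_{B_{4\sigma}}f_0^2\,d\nu\le2\sigma^2\int|\nabla f|^2d\nu$. Choose $2$-Lipschitz functions $\psi_1,\psi_2$ with $\psi_1^2+\psi_2^2=1$, such that $\psi_1=1$ on $B_{3\sigma}$ and $\psi_2=1$ outside $B_{4\sigma}$. Then $f_i=\psi_if_0$ satisfies $\int|\nabla f_i|^2d\nu\le C\int|\nabla f|^2d\nu$ for $i=1,2$. By Rothaus's lemma \cite[Lemma~5.1.4]{BGL14} and the subadditivity of entropy,
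\[
\Ent_\nu f^2\le\Ent_\nu f_0^2+2\int f_0^2\,d\nu\le\sum_{i=1}^2\Big(\Ent_\nu f_i^2+2\int f_i^2\,d\nu\Big).
\]
Now \eqref{eq:inner} and \eqref{eq:outer} prove part (b).

\subsection{Removing the Noise}
We use the following result of Adamczak and Wolff \cite[Theorem~1.2]{AW15}. If $W$ satisfies a logarithmic Sobolev inequality, then for every polynomial $P$ of degree $d$ and every $\ell\ge2$,
\begin{equation}\label{eq:AW}
\|P(W)-\E P(W)\|_\ell\le C_d\sum_{k=1}^d\sum_{\mathcal J}\ell^{\#\mathcal J/2}\,\|\E\nabla^kP(W)\|_{\mathcal J}.
\end{equation}
Here $C_d$ depends only on $d$ and on the logarithmic Sobolev constant.

Given a polynomial $f$ of degree $d$, let $P(w)=\E f(w+i\sigma g')$ be its Hermite transform. This is a real polynomial of degree $d$, and $\E P(x+\sigma g)=f(x)$ for all $x\in\R^n$. Differentiating this identity gives $\E\nabla^kP(W)=\E\nabla^kf(X)$. Jensen's inequality, conditionally on $X$, gives
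\[
\|f(X)-\E f(X)\|_\ell\le\|P(W)-\E P(W)\|_\ell .
\]
So \eqref{eq:AW} holds with $(f,X)$ in place of $(P,W)$. Markov's inequality, optimized over $\ell$, gives part (c). The proof of Theorem~\ref{thm:main} is complete. \qed

\subsection{The Threshold and the Restriction to Polynomials Are Necessary}\label{sec:tight}

\begin{proposition}
For Ising spins, $\beta>\beta_c$ and $h=0$,
\[
\liminf_{n\to\infty}\frac1n\,\E\Big\|\int xx^\top d\mu_h\Big\|>0 .
\]
Hence (a) fails with probability bounded away from zero. If $\xi$ is even, the same is true of (b) and (c).
\end{proposition}
\begin{proof}
By the Parisi formula, $\frac1n\E\log\int e^{\beta H}d\pi$ converges to the minimum $\mathcal P(\beta)$ of a functional of probability measures $\alpha$ on $[0,1]$. Moreover $\mathcal P$ is differentiable, with $\mathcal P'(\beta)=\beta(\xi(1)-\int\xi\,d\alpha)$ for any minimizer $\alpha$ \cite[Chapter~3]{Pan13}. At $\alpha=\delta_0$ the functional equals $\beta^2\xi(1)/2$. So $\alpha\ne\delta_0$ when $\beta>\beta_c$.

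Convexity in $\beta$ and Gaussian integration by parts now give $\E\mu_h^{\otimes2}[\xi(R)]\to\int\xi\,d\alpha>0$. With $M=\int xx^\top d\mu_h$, which has trace $n$, we have
\[
\mu_h^{\otimes2}[\xi(R)]\le\xi(1)|M|^2/n^2\le\xi(1)\|M\|/n .
\]
This proves the first claim. Since $\|M\|\le n$, it follows that $\|M\|\ge cn$ with probability bounded away from zero. If $\xi$ is even then $\mu_h$ is centered, so on this event some linear function with a unit coefficient vector has variance at least $cn$. This is incompatible with (b) and with (c).
\end{proof}

Lastly, take Ising spins, $h=0$ and $\xi(s)=s^p$. Fix $\ve>0$, let $p$ be large, and suppose that
\[
(1+\ve)\sqrt{2\log p/p}\le\beta\le(1-\ve)\sqrt{2\log2}.
\]
This range lies below $\beta_c$. El Alaoui \cite[Theorem~1.1]{ElA24} shows that, with high probability, all but an exponentially small part of the Gibbs measure lies in clusters of exponentially small mass, at pairwise Hamming distance $\Omega(n)$. Take a union of clusters with mass close to $1/2$. The Hamming distance to this union is a $1$-Lipschitz function with variance $\Omega(n^2)$. Thus Lipschitz concentration fails for these measures, while Theorem~\ref{thm:main} applies to all of their polynomials.

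\end{document}
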